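\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[paper=a4paper,textwidth=425pt,textheight=650pt,marginratio=1:1]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{con}[theorem]{Conjecture}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\bs}{\backslash}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Un}{\operatorname{U}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\diag}{\operatorname{diag}}
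\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Anti-de Sitter five-manifolds]{Anti-de Sitter five-manifolds and complex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every compact quotient of five-dimensional anti-de Sitter space by a torsion-free subgroup of $\SO_0(4,2)$ is a bundle of timelike geodesics over a negatively curved projective surface, and we characterize these quotients in terms of complex geometry. This proves Tholozan's geometric fibration conjecture for this space.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be the anti-de Sitter space of dimension five, i.e., the quadric of vectors of square $-1$ in $\R^{4,2}$, and let $G:=\SO_0(4,2)$. We shall describe the discrete subgroups of $G$ which act properly and cocompactly on $X$ by means of compact complex surfaces. We begin with the general problem to which this question belongs.

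\subsection{Compact Clifford--Klein forms}
Let $Z=G'/H'$ be a homogeneous space of reductive type, and let $K'\subset G'$ be a maximal compact subgroup such that $K'\cap H'$ is maximal compact in $H'$. A compact quotient $\Gamma\bs Z$ is called {\it standard} if $\Gamma$ is virtually contained in a connected reductive subgroup which acts properly on $Z$. We refer to \cite[Section 1.2]{MO} for a recent account. A standard quotient fibers over a Riemannian locally symmetric space, after passage to a finite cover. Tholozan \cite{Th} conjectured that a fibration of the same kind is always present:

\begin{con}\label{con fibration}
Let $\Gamma\subset G'$ be a torsion-free discrete subgroup which acts properly and cocompactly on $Z$. Then $Z$ admits a smooth $\Gamma$-equivariant fibration over a contractible manifold, with fibers that are translates of $K'/(K'\cap H')$.
\end{con}

For the group manifolds $\SO(d,1)$, and in particular for anti-de Sitter space of dimension three, this follows from the work of Gu\'eritaud and Kassel \cite{GK}. The exotic quotients of $\SO(2d,2)/\Un(d,1)$ found by Monclair, Schlenker and Tholozan \cite{MST} are built from such fibrations. For general $Z$ a homotopy-theoretic consequence of the conjecture was proved by Kassel, Morita and Tholozan \cite{KMT}.

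\subsection{The anti-de Sitter case}
For $Z=X$ the fibers in Conjecture \ref{con fibration} are the timelike geodesics, that is, the circles cut out by negative definite planes. Kulkarni \cite{Ku} obtained compact quotients of $X$ from lattices in $\Un(2,1)$, and Zeghib \cite{Ze} conjectured that compact anti-de Sitter quotients of dimension at least five are always standard. For an arbitrary compact quotient, Kassel and Tholozan \cite{KT} proved that $\Gamma$ is word hyperbolic and Anosov. Their theorem is our point of departure.

In order to state the results we identify $G$ with $\SU(2,2)/\{\pm1\}$. Thus $G$ acts on $\Pb(V)$, where $V=\C^4$ carries a Hermitian form of signature $(2,2)$, determined by $G$ up to a real factor. The domain $\Omega\subset\Pb(V)$ of negative lines has an invariant pseudo-K\"ahler metric of complex signature $(2,1)$. By a {\it spacelike surface} we mean a compact connected complex surface $S$, together with a homomorphism $\rho:\pi_1(S)\to G$ and a $\rho$-equivariant holomorphic immersion $\widetilde S\to\Omega$ of the universal cover along which the metric is positive definite. Either sign of the Hermitian form is allowed here. We call $\rho$ the {\it monodromy}.

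\begin{theorem}\label{thm classification}
For a subgroup $\Gamma\subset G$ the following are equivalent:
\begin{enumerate}
\item $\Gamma$ is discrete and torsion-free, and acts properly and cocompactly on $X$.
\item $\Gamma$ is the image of the monodromy of a spacelike surface $S$ which is not covered by the bidisc.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm fibration}
Let $\Gamma$ and $S$ be as in Theorem \ref{thm classification}. Then the following hold.
\begin{enumerate}
\item $\Gamma\simeq\pi_1(S)$, and $\Gamma\bs X$ is a smooth circle bundle over $S$ whose fibers are timelike geodesics.
\item $S$ has ample canonical bundle and a K\"ahler metric whose curvature is strongly negative in the sense of Siu. Its Chern numbers satisfy $2c_2<c_1^2\leq 3c_2$.
\end{enumerate}
In particular, Conjecture \ref{con fibration} holds for $X$.
\end{theorem}

It follows that $\Gamma$ is always a K\"ahler group. Moreover, by Siu's rigidity theorem \cite{Si} the abstract group $\Gamma$ determines $S$ up to complex conjugation. Kulkarni's examples correspond to the case where $\widetilde S$ is a ball in a projective plane. We do not take up Zeghib's conjecture itself, and nothing below depends on whether it is true.

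The proof runs as follows. The limit set $\Lambda$ of $\Gamma$ is a topological three-sphere in $\partial\Omega$, and we must fill it by a complex surface. In suitable coordinates $\Lambda$ is the graph of a continuous function $f(u,s)$ on $\C\times\R$. If $\Lambda$ is not contained in a plane, then its small pieces are typically very eccentric. We deduce from this that $f$ is a weak solution of the complex Burgers equation $f_{\bar u}=ff_s$, see Proposition \ref{prop Burgers}. A conservation law and Liouville's theorem then show that $f$ extends holomorphically in $s$ to a half-plane. The graph of the extension is the desired surface, see Proposition \ref{prop surface}. Finally a Schwarz lemma bounds its second fundamental form, and this bound yields both the curvature estimate and the fibration.

Several of these steps have classical models. Rescaling at a point of density is a standard device in rigidity theory, see for instance \cite{Tu}. For smooth $f$ the Burgers equation says that $\Lambda$ is a shear-free congruence of light rays, and the link with complex surfaces is Kerr's theorem \cite{Pe}. Sufficiently regular maximally complex cycles in $\C^n$ are filled by the theorem of Harvey and Lawson \cite{HL}. As we have no such regularity for $\Lambda$, we argue directly. The Schwarz lemma is a holomorphic relative of Ishihara's bound for maximal spacelike submanifolds \cite{Is}.

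\section{Notation}

We write vectors of $V$ as $z=(w,u,v,\tau)$ and choose the coordinates such that the Hermitian form is $\la\cdot,\cdot\ra=i\beta$, where
$$\beta(z,z'):=\tau\bar w'-w\bar\tau'+u\bar v'-v\bar u'.$$
Elements of $G$ are regarded as matrices up to sign. Let $Q=\partial\Omega\subset\Pb(V)$ be the set of null lines.

The representation $\R^{4,2}$ is a real form of $\bigwedge^2V$, and we use two standard features of this identification. First, the Klein correspondence matches the null lines of $\R^{4,2}$ with the projective lines contained in $Q$, and the isotropic planes of $\R^{4,2}$ with the points of $Q$. It respects incidence. Second, if $g$ has singular values $e^{\pm\mu_1},e^{\pm\mu_2}$ on $V$, with $\mu_1\geq\mu_2\geq0$, then its singular values on $\R^{4,2}$ are
\begin{equation}\label{eq singular}
e^{\pm(\mu_1+\mu_2)},\quad e^{\pm(\mu_1-\mu_2)},\quad 1,\quad 1.
\end{equation}

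Put $o:=[1:0:0:0]$ and $\infty:=[0:0:0:1]$. By setting $w=1$ we identify the complement of the plane $\infty^\perp$ with $\C^3$. On $\C^3$ we define
$$s:=\tau-\bar uv,\qquad d(z,z'):=|\beta(z,z')|.$$
Then $(u,s,v)$ is a system of real analytic coordinates on $\C^3$. We have $d(z,o)=|\tau|$ and $\la z,z\ra=-2\im s$, so that $Q\cap\C^3=\{\im s=0\}$ and $\Omega\cap\C^3=\{\im s>0\}$. Let $\pr:Q\cap\C^3\to\C\times\R$ be the map $z\mapsto(u,s)$.

The stabilizer $G_\infty$ of $\infty$ acts on $\C^3$ by complex affine maps. This group of maps is generated by
\begin{align*}
n_{z'}(u,v,\tau)&=(u+u',\,v+v',\,\tau+\tau'+\bar u'v-\bar v'u) &&(z'\in Q\cap\C^3),\\
m_A(u,v,\tau)&=(A(u,v),\,\tau\det A) &&(A\in\GL_2^+(\R)),
\end{align*}
and by the rotations $(u,v,\tau)\mapsto(e^{it}u,e^{it}v,\tau)$. Let $M$ be the compact subgroup of $G_\infty$ which corresponds to the rotations and to $\SO(2)\subset\GL_2^+(\R)$. Let $P$ be the group of all $p=n_{z'}m_A$ with $A=\left(\begin{smallmatrix}a&0\\c&b\end{smallmatrix}\right)$ and $a,b>0$. Then $G_\infty=PM$. In the coordinates $(u,s,v)$ the element $p$ is given by
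\begin{equation}\label{eq action}
(u,s,v)\mapsto\big(au+u',\ abs-ac|u|^2+s'-2a\re(\bar uv'),\ bv+cu+v'\big).
\end{equation}
Hence $p$ induces a diffeomorphism $\bar p$ of $\C\times\R$ with Jacobian $a^3b$, and is affine on the fibers of $\pr$. For a function $f:\C\times\R\to\C$ we denote by $p\cdot f$ the function whose graph is the image under $p$ of the graph $\{v=f(u,s)\}$. We set
$$\|p\|:=\|A\|,\qquad \delta(p):=\det A,\qquad e(p):=\|A\|^2/\det A\geq1,$$
and extend these functions to $G_\infty$ by right $M$-invariance. Note that $d(pz,pz')=\delta(p)\,d(z,z')$, and that the {\it eccentricity} $e$ satisfies $e(p^{-1}q)\leq e(p)e(q)$.

Until the end of Section \ref{sec filling} we let $\Gamma\subset G$ be a torsion-free discrete subgroup which acts properly and cocompactly on $X$. According to \cite{KT} the function $\mu_1-\mu_2$ grows at least linearly with the word length on $\Gamma$. By \cite{KLP} or \cite{BPS} this has the following consequence.

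\begin{theorem}\label{thm Anosov}
The group $\Gamma$ is word hyperbolic. There is a compact invariant set $\Lambda\subset Q$, equivariantly homeomorphic to $\partial\Gamma$, with the following properties.
\begin{enumerate}
\item\label{item transverse} Distinct points of $\Lambda$ are not orthogonal.
\item\label{item dynamics} Every sequence of distinct elements $\gamma_j\in\Gamma$ has a subsequence along which $\gamma_j$, divided by its operator norm, converges to an operator of rank one with image $z_+$ and kernel $z_-^\perp$, for some $z_\pm\in\Lambda$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lemma lines}
Every projective line contained in $Q$ meets $\Lambda$ in exactly one point.
\end{lemma}

\begin{proof}
Uniqueness follows from Theorem \ref{thm Anosov}(\ref{item transverse}). For the existence, let $\ell\subset\R^{4,2}$ be the corresponding null line, and choose $x_j\in X$ with $\R x_j\to\ell$. Write $x_j=\gamma_jc_j$ with $c_j\in X$ bounded. Let $\gamma_j=k_ja_jk_j'$ be a Cartan decomposition, where we may assume that $k_j\to k$. Let $\Pi\subset\R^{4,2}$ be the isotropic plane on which $a_j$ has the eigenvalues $e^{\mu_1\pm\mu_2}$. Both of them tend to infinity. The quadratic form is non-negative on the sum of the other eigenspaces, and therefore the $\Pi$-component of $k_j'c_j$ stays away from $0$. It follows that $\ell\subset k\Pi$. The plane $k\Pi$ corresponds to the point $z_+$ of Theorem \ref{thm Anosov}(\ref{item dynamics}).
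\end{proof}

In particular $\Lambda$ is infinite. We recall some facts on non-elementary hyperbolic groups, see \cite{Bo}. Every subgroup of finite index acts minimally on $\Lambda$, the attracting fixed points of its elements are dense in $\Lambda$, and $\Gamma$ acts cocompactly on the set of triples of distinct points of $\Lambda$. The attracting fixed point of $\gamma\neq1$ is the eigenline of its unique eigenvalue of largest modulus.

\section{Rescaling the limit set}

By a {\it translate} we mean a set $F=g\Lambda$ with $g\in G$ and $\infty\in F$. Then $F^\circ:=F\setminus\{\infty\}$ is contained in $\C^3$, and $d$ vanishes on $F^\circ\times F^\circ$ only along the diagonal. We put $B_F(y,r):=\{z\in F^\circ\mid d(y,z)<r\}$, and omit the index when $F$ is understood.

A {\it compact family} is a set $\Fc=\{g\Lambda\mid g\in\mathcal C\}$, where $\mathcal C\subset G$ is compact and $o,\infty\in g\Lambda$ for all $g\in\mathcal C$. Enlarging $\mathcal C$, we always assume that $M\mathcal C=\mathcal C$.

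\begin{lemma}\label{lemma graph}
Let $F=g\Lambda$ be a translate.
\begin{enumerate}
\item\label{item growth} If $z\in F^\circ$ leaves every bounded subset of $\C^3$, then $|\tau|\to\infty$, $|u|+|v|=o(|\tau|)$ and $|u|+|s|\to\infty$. This holds uniformly for $g$ in compact sets.
\item $F^\circ$ is the graph of a function $f_F:\C\times\R\to\C$, and $f_F(u,s)$ is continuous in $(g,u,s)$.
\end{enumerate}
In particular $\Lambda$ is homeomorphic to the three-sphere.
\end{lemma}

\begin{proof}
Suppose that $g_j\to g$ and that $z_j\in(g_j\Lambda)^\circ$ leaves every bounded set. Every accumulation point of $z_j$ in $\Pb(V)$ belongs to $g\Lambda\cap\infty^\perp=\{\infty\}$. Hence $|\tau|\to\infty$ and $|u|+|v|=o(|\tau|)$. If $u$ remains bounded, then $s=\tau+o(|\tau|)$. This proves (1).

The closure of the fiber $\pr^{-1}(u,s)$ is a projective line in $Q$. Its additional point $[0:0:1:\bar u]$ lies in $\infty^\perp\setminus\{\infty\}$ and thus not in $F$. By Lemma \ref{lemma lines} the set $F^\circ$ is a graph. The function $(g,u,s)\mapsto f_{g\Lambda}(u,s)$ has a closed graph and is locally bounded by (1), so it is continuous.
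\end{proof}

An element $p\in G_\infty$ will be called an {\it $\Fc$-frame} for the ball $B_F(y,r)$ if
$$p(o)=y,\qquad\delta(p)=r,\qquad p^{-1}F\in\Fc.$$
In that case $B_F(y,Rr)=p\,B_{p^{-1}F}(o,R)$ for all $R>0$.

\begin{lemma}\label{lemma frames}
There exists a compact family $\Fc_0$ such that every ball in every translate has an $\Fc_0$-frame in $P$.
\end{lemma}

\begin{proof}
Let $\mathcal T$ be a compact set of triples of distinct points of $\Lambda$ which meets every $\Gamma$-orbit of such triples. The group $G$ is transitive on pairs of non-orthogonal points of $Q$. Hence there is a compact set $\mathcal C_0\subset G$ such that every triple in $\mathcal T$ is mapped by some $h\in\mathcal C_0$ to a triple $(\infty,o,z)$ with $d(o,z)=1$. We may discard those $h$ for which $h\Lambda$ does not contain both $o$ and $\infty$. Let $\Fc_0$ be the family defined by $M\mathcal C_0$.

Let $F=g\Lambda$, $y\in F^\circ$ and $r>0$. By Lemma \ref{lemma graph} the set $F^\circ$ is connected and $d(y,\cdot)$ is unbounded on it. So there is $y'\in F^\circ$ with $d(y,y')=r$. Choose $\gamma\in\Gamma$ such that $(g\gamma)^{-1}(\infty,y,y')\in\mathcal T$, and let $h$ be attached to this triple. Then $q:=g\gamma h^{-1}$ fixes $\infty$, maps $o$ to $y$ and satisfies $\delta(q)=r$. If we write $q=pk$ with $p\in P$ and $k\in M$, then $p^{-1}F=kh\Lambda\in\Fc_0$.
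\end{proof}

For $k\in\SO(2)$ and a Borel set $E\subset F^\circ$ we let $\nu_k(E)$ be the Lebesgue measure of $\pr(m_kE)$. We equip $F^\circ$ with the Radon measure $\nu:=\nu_1+\nu_{k_0}$, where $k_0$ is the rotation by a right angle.

\begin{lemma}\label{lemma volume}
Let $p$ be an $\Fc$-frame for $B(y,r)$. With constants depending only on $\Fc$ and on $R>0$ the following hold.
\begin{enumerate}
\item\label{item volume} $\nu(B(y,Rr))\asymp r^2e(p)$.
\item\label{item diameter} $\|p\|$ is at most a constant times the Euclidean diameter of $B(y,r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $p=n_ym_A\in P$. By Lemma \ref{lemma graph} the sets $\pr(B_{F'}(o,R))$ with $F'\in\Fc$ are uniformly bounded and contain a fixed neighborhood of the origin. For $k\in\SO(2)$ we write $m_kp=p'm_{k'}$ with $p'\in P$ and $k'\in\SO(2)$. The entry $a'$ of $p'$ is the length of the first row of $kA$. With $F'=m_{k'}p^{-1}F\in\Fc$ we have
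$$\pr\big(m_kB(y,Rr)\big)=\bar p'\big(\pr B_{F'}(o,R)\big).$$
By \eqref{eq action} this set has measure $\asymp a'^2r$, and its projection to the $u$-plane has diameter $\asymp a'$. As $k$ runs over $\{1,k_0\}$, the number $a'$ runs over the lengths of the two rows of $A$. Both assertions follow.
\end{proof}

\begin{cor}\label{cor homogeneous}
With constants independent of the translate $F$ the following hold.
\begin{enumerate}
\item $d(x,z)\leq C\max(d(x,y),d(y,z))$ on $F^\circ$, and $\nu$ is doubling with respect to $d$.
\item\label{item packing} If $r\leq t$, then an $r$-separated subset of $B(y,t)$ has at most $C(t/r)^2$ elements.
\item\label{item neighbors} Let $p,p'\in P$ be $\Fc_0$-frames for $B(y,r)$ and $B(y',r)$, where $d(y,y')\leq Rr$. Then $p^{-1}p'$ lies in a compact subset of $P$ which depends only on $R$.
\end{enumerate}
\end{cor}

\begin{proof}
For the inequality in (1) we apply the inverse of a frame and reduce to $F\in\Fc_0$, $y=o$ and $\max(d(x,o),d(o,z))=1$. Then $x$ and $z$ are bounded by Lemma \ref{lemma graph}. The doubling property follows from Lemma \ref{lemma volume}(\ref{item volume}).

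In (2) we may likewise assume that $F\in\Fc_0$, $y=o$ and $t=1$. For a small constant $c$ the balls of radius $cr$ about the given points are disjoint, lie in $B(o,C)$, and have measure at least a constant times $r^2$.

In (3) the element $q=p^{-1}p'$ is a frame for a ball of radius $1$ in $p^{-1}F\in\Fc_0$, and this ball lies in a bounded subset of $\C^3$. Now $\delta(q)=1$, the point $q(o)$ is bounded, and $\|q\|$ is bounded by Lemma \ref{lemma volume}(\ref{item diameter}).
\end{proof}

Thus $(F^\circ,d,\nu)$ is a space of homogeneous type, and the Vitali covering lemma and the Lebesgue density theorem are available, see \cite{CW}.

\section{Derivation of the complex Burgers equation}

\begin{lemma}\label{lemma loxodromic}
If $\Lambda$ spans $V$, then $\Gamma$ contains an element whose eigenvalues on $V$ have four distinct moduli.
\end{lemma}

\begin{proof}
Let $V'\neq0$ be a subspace which is invariant under a subgroup of finite index, and let $0\neq x\in V'$. Some element of this subgroup has a repelling fixed point which is not orthogonal to $x$. Its attracting fixed point then lies in $V'$, and minimality gives $V'=V$. Hence the Lie algebra $\lf$ of the Zariski closure of $\Gamma$ acts irreducibly on $V$, and is therefore semisimple. If $\lf$ has real rank two, then the assertion follows from Benoist's theorem \cite{Be} that the Jordan projections of a Zariski dense subgroup span a closed cone with non-empty interior.

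Suppose now that $\lf$ has real rank one and that the assertion fails. After a conjugation $\lf$ is stable under $Z\mapsto Z^*$, the adjoint for the standard inner product of $\C^4$, and $H=\diag(-1,0,0,1)$ spans a maximal abelian subspace of Hermitian elements of $\lf$. Let $\lf_j$ be the $j$-eigenspace of $\operatorname{ad}H$ in $\lf$. The elements of $\lf_1$ have the form
$$Z(w,u,v,\tau)=(0,\,u'w,\,v'w,\,\bar u'v-\bar v'u).$$
The bracket $[Z,Z^*]$ is Hermitian and commutes with $H$, so it is a multiple of $H$. Its middle block equals $xx^*-yy^*$, with the column vectors $x=(u',v')$ and $y=(-v',u')$. This block vanishes only if $v'=\pm iu'$, and the sign is constant on the vector space $\lf_1$.

The attracting fixed points of the elements of $\Gamma$ lie in the orbit of $\infty$ under the analytic subgroup of $\lf$. By the Bruhat decomposition this compact orbit is $\{\infty\}\cup\exp(\lf_1+\lf_2)\,o$, and it is contained in the plane $v=\pm iu$. This contradicts the hypothesis.
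\end{proof}

\begin{lemma}\label{lemma eccentric}
Assume that $\Lambda$ spans $V$, and let $F$ be a translate. Then for $\nu$-almost every $y\in F^\circ$ one has
$$\limsup_{r\to0}\,r^{-2}\nu(B(y,r))=\infty.$$
\end{lemma}

\begin{proof}
Otherwise there are a constant $C_0$ and a set $E$ of positive measure such that $\nu(B(y,r))\leq C_0r^2$ for all $y\in E$ and $r\leq1$. By Lemma \ref{lemma volume} the $\Fc_0$-frames of all these balls have eccentricity at most some constant $C_1$. Let $y_0\in E$ be a point of density, and let $p_j\in P$ be frames for $B(y_0,r_j)$, where $r_j\to0$. Write $p_j^{-1}F=g_j\Lambda\in\Fc_0$. We may assume that $g_j\to g$, and we put $F_*:=g\Lambda$.

Let $y\in F_*^\circ$ and $r\leq1$. Since $y_0$ is a point of density and $\nu$ is doubling, there are $y_j\in E$ with $p_j^{-1}y_j\to y$. Let $p_j'\in P$ be frames for $B_F(y_j,rr_j)$. The elements $p_j^{-1}p_j'$ map $o$ to $p_j^{-1}y_j$, and they have $\delta=r$ and $e\leq C_1^2$. A subsequence therefore converges, and the limit is an $\Fc_0$-frame for $B_{F_*}(y,r)$. We conclude that
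\begin{equation}\label{eq bounded}
\nu(B_{F_*}(y,r))\leq C_2r^2\qquad(y\in F_*^\circ,\ r\leq1).
\end{equation}

By Lemma \ref{lemma loxodromic} the set $F_*$ is preserved by an element $h\in g\Gamma g^{-1}$ with eigenvalues of moduli $t_1>t_2>t_2^{-1}>t_1^{-1}$. Passing to $h^{-1}$ if necessary, we may assume that its attracting fixed point is not $\infty$. As the maps $n_{z'}$ preserve $d$ and $\nu$, we may assume that it is $o$. The points $h^{-j}\infty$ converge to the repelling fixed point, which is not orthogonal to $o$. Hence $h^{-j}\infty=\bar n_j\infty$ for a convergent sequence $\bar n_j$ in the unipotent radical of the stabilizer of $o$.

Put $q_j:=h^j\bar n_j$. It fixes $o$ and $\infty$, and the sets $q_j^{-1}F_*=\bar n_j^{-1}F_*$ belong to a compact family. Moreover $q_j$ acts in the same way as $h^j$ on the line $o$ and on $o^\perp/o$. Since $m_A$ is represented by the block matrix $\diag(\delta^{-1/2},\delta^{-1/2}A,\delta^{1/2})$ with $\delta=\det A$, we obtain $\delta(q_j)=t_1^{-2j}$ and $e(q_j)\geq t_2^{2j}$. By Lemma \ref{lemma volume}(\ref{item volume}) this contradicts \eqref{eq bounded}.
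\end{proof}

\begin{lemma}\label{lemma count}
Assume that $\Lambda$ spans $V$, and let $B$ be a ball in a translate. Then an $r$-separated subset of $B$ has $o(r^{-2})$ elements as $r\to0$.
\end{lemma}

\begin{proof}
Let $B'$ be a ball which contains $B(y,1)$ for all $y\in B$, and let $B''$ be related to $B'$ in the same way. Fix $\varepsilon>0$. By Lemma \ref{lemma eccentric} almost every point of $B'$ is the center of a ball of some radius $t\leq1$ and of measure at least $t^2/\varepsilon$. By the covering lemma there are finitely many disjoint balls $B(y_i,t_i)$ of this kind such that the enlarged balls $B(y_i,Ct_i)$ cover $B'$ up to a set of measure $\varepsilon$. Note that $\sum t_i^2\leq\varepsilon\,\nu(B'')$.

Let $r\leq\min t_i$, and consider the disjoint balls of radius $cr$ about the points of an $r$-separated subset of $B$. By Corollary \ref{cor homogeneous}(\ref{item packing}), at most $C'r^{-2}\sum t_i^2$ of them meet one of the enlarged balls. The others have total measure at most $\varepsilon$, so their number is at most $C'\varepsilon r^{-2}$.
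\end{proof}

For a $C^1$-function $f:\C\times\R\to\C$ we put
$$\mathcal B[f]:=f_{\bar u}-ff_s.$$
The restriction of $du\wedge dv\wedge d\tau$ to the graph of $f$ is $\mathcal B[f]\,du\wedge d\bar u\wedge ds$, and pull-back by $p\in P$ multiplies $du\wedge dv\wedge d\tau$ by $\delta(p)^2$. Hence for every Borel set $E\subset\C\times\R$
\begin{equation}\label{eq scaling}
\int_{\bar pE}\big|\mathcal B[p\cdot f]\big|=\delta(p)^2\int_E\big|\mathcal B[f]\big|.
\end{equation}
The point of this formula is that the eccentricity does not occur in it.

\begin{prop}\label{prop Burgers}
For every translate $F$ there are smooth functions $f_r$ on $\C\times\R$ such that, as $r\to0$, one has $f_r\to f_F$ locally uniformly and $\mathcal B[f_r]\to0$ in $L^1_{\rm loc}$.
\end{prop}

\begin{proof}
If $\Lambda$ does not span $V$, then $F$ lies in a plane through $\infty$. Then $f_F$ is a complex affine function of $u$, and we take $f_r=f_F$. Assume now that $\Lambda$ spans $V$.

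Fix $\varphi\in C_c^\infty(\C\times\R)$ with $0\leq\varphi\leq1$ and $\varphi=1$ on $\pr B_{F'}(o,1)$ for all $F'\in\Fc_0$. By Lemma \ref{lemma graph} there is $R$ such that the support $E$ of $\varphi$ is contained in $\pr B_{F'}(o,R)$ for all $F'\in\Fc_0$. Let $\{y_i\}$ be a maximal $r$-separated subset of $F^\circ$, let $p_i\in P$ be an $\Fc_0$-frame for $B(y_i,r)$, and put $\varphi_i:=\varphi\circ\bar p_i^{-1}$. Then $\varphi_i$ equals $1$ on $\pr B(y_i,r)$, and its support $\bar p_iE$ lies in $\pr B(y_i,Rr)$. In particular the sum $\sum\varphi_i$ is locally finite and at least $1$. With $0$ denoting the zero function we define
$$f_r:=\sum_j\varphi_j\,(p_j\cdot0)\Big/\sum_j\varphi_j.$$

Fix $i$ and put $q_j=p_i^{-1}p_j$. As $P$ is affine on the fibers of $\pr$, we have
$$p_i^{-1}\cdot f_r=\sum_j(\varphi\circ\bar q_j^{-1})\,(q_j\cdot0)\Big/\sum_j\varphi\circ\bar q_j^{-1}.$$
On $E$ only the indices with $d(y_i,y_j)\leq CRr$ contribute. By Corollary \ref{cor homogeneous} their number is bounded and the corresponding $q_j$ lie in a fixed compact set. Therefore $p_i^{-1}\cdot f_r$ and its first derivatives are bounded on $E$, uniformly in $i$ and $r$. Now \eqref{eq scaling} gives
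$$\int_{\bar p_iE}\big|\mathcal B[f_r]\big|\leq C'r^2.$$
By Lemma \ref{lemma count} a given compact set meets only $o(r^{-2})$ of the sets $\bar p_iE$. Hence $\mathcal B[f_r]\to0$ in $L^1_{\rm loc}$.

The function $p_i^{-1}\cdot f_F$ is bounded on $E$ as well. By \eqref{eq action} it follows that $|f_r-f_F|\leq C'\|p_i\|$ on $\bar p_iE$. The Euclidean diameter of $B(y,r)$ tends to $0$ with $r$, locally uniformly in $y$. So Lemma \ref{lemma volume}(\ref{item diameter}) shows that $f_r\to f_F$ locally uniformly.
\end{proof}

\section{Filling the limit set by a complex surface}\label{sec filling}

Let $F$ be a translate which contains $o$. The set $F\setminus\{o,\infty\}\simeq\R^3\setminus\{0\}$ is simply connected, and $\tau$ does not vanish on it. We let $\arg\tau$ be the continuous branch on this set which vanishes on the ray $\{u=0,\ s>0\}$.

\begin{lemma}\label{lemma argument}
There is a sign $\epsilon$, independent of $F$, such that $\arg\tau=\epsilon\pi$ on the ray $\{u=0,\ s<0\}$, and such that $-\pi<\epsilon\arg\tau<2\pi$ everywhere on $F\setminus\{o,\infty\}$.
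\end{lemma}

\begin{proof}
On $Q\cap\C^3$ we have $\im\tau=\im(\bar uv)$. So $\tau(z)$ equals a real number $t$ if and only if $\pr(m_kz)=(0,t)$ for some $k\in\SO(2)$. By Lemma \ref{lemma graph} this equation determines $z\in F^\circ$ as a continuous function of $(k,t)$. Hence the subsets $\{\tau>0\}$ and $\{\tau<0\}$ of $F^\circ$ are connected. The range of $\arg\tau$ is therefore an interval which contains exactly one point of $2\pi\Z$ and exactly one point of $\pi+2\pi\Z$. This proves the assertions for a given $F=g\Lambda$.

The sign depends continuously on $g$. The set of all $g$ with $o,\infty\in g\Lambda$ is connected, as it fibers over the pairs of distinct points of $\Lambda$ with fiber the connected stabilizer of $(o,\infty)$.
\end{proof}

If we change the sign of the Hermitian form, then $(w,u,-v,-\tau)$ is an admissible system of coordinates and $\epsilon$ is replaced by $-\epsilon$. From now on we assume that $\epsilon=1$. We write $\C_+$ for the upper half-plane.

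\begin{prop}\label{prop extension}
For every translate $F$ the function $f=f_F$ has a continuous extension to $\C\times\overline{\C_+}$ which is holomorphic in $s$. It satisfies $f(u,s)=o(|s|)$ for $|s|\to\infty$, locally uniformly in $u$.
\end{prop}

\begin{proof}
We first extend $f(u,\cdot)$ for a fixed $u$. After applying a map $n_{z'}$ we may assume that $u=0$ and $o\in F$, see \eqref{eq action}. We regard $\tau=s+\bar uf$ as a function on $\C\times\R$. By Lemma \ref{lemma graph} we have $|u|+|f|\leq C(1+|\tau|)$, and consequently
\begin{equation}\label{eq tau lower}
1+|\tau|\geq c\max\Big(1+|u|,\ \frac{|s|}{1+|u|}\Big).
\end{equation}

Consider the sector $-\pi<\arg\tau<2\pi$ on the Riemann surface of the logarithm. On it the function $\sigma(\tau):=(\tau/i)^{1/4}$ has positive real part. For an integer $j\geq12$ we define holomorphic functions on the sector by integrating along rays:
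$$\Phi(\tau):=-\int_\tau^\infty(1+\sigma(t))^{-j}\,dt,\qquad\Psi(\tau):=-\int_\tau^\infty\Phi(t)\,dt.$$
The functions $\Phi'$, $\Phi$ and $\Psi$ are $O((1+|\tau|)^{-k})$ with $k=3,2,1$, respectively. Moreover $\Phi$ has a limit at $0$, and $|\Phi(\tau)-\Phi(0)|\leq|\tau|$. By Lemma \ref{lemma argument} we can define
$$J(u):=\int_\R\Phi(\tau(u,s))\,ds.$$
It follows from \eqref{eq tau lower} that $J$ is continuous and bounded. As $\arg\tau$ takes the values $0$ and $\pi$ on the line $u=0$, Cauchy's theorem gives $J(0)=0$.

We claim that $J$ vanishes identically. Put $\tau_r=s+\bar uf_r$, with $f_r$ as in Proposition \ref{prop Burgers}. On a compact subset of $\{u\neq0\}$ and for small $r$, the function $\tau_r$ lifts to the sector by its proximity to $\tau$. The chain rule gives
$$\partial_{\bar u}\Big(\frac{\Phi(\tau_r)}{\bar u}\Big)-\partial_s\Big(\frac{f_r\Phi(\tau_r)}{\bar u}-\frac{\Psi(\tau_r)}{\bar u^2}\Big)=\Phi'(\tau_r)\,\mathcal B[f_r].$$
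Letting $r\to0$ we obtain the identity of distributions
$$\partial_{\bar u}\Big(\frac{\Phi(\tau)}{\bar u}\Big)=\partial_s\Big(\frac{f\Phi(\tau)}{\bar u}-\frac{\Psi(\tau)}{\bar u^2}\Big)\qquad(u\neq0).$$
The expression differentiated on the right tends to $0$ as $|s|\to\infty$, locally uniformly in $u$. Integration over $s$ thus shows that $J(u)/\bar u$ is holomorphic on $\C\setminus\{0\}$. This function is $o(|u|^{-1})$ at the origin and tends to $0$ at infinity. The claim now follows from Liouville's theorem.

Next we let $u\to0$ in the identity
$$\int_\R\frac{\Phi(\tau(u,s))-\Phi(s)}{\bar u}\,ds=0.$$
For small $u$ we have $|\tau-s|\leq C'|u|(1+|s|)$. On the interval $|s|\leq4C'|u|$ the integrand is bounded, so this interval contributes $O(|u|)$. On its complement we have $|\tau-s|\leq|s|/2$, and by continuity in $u$ the points $\tau$ and $s$ lie on the same sheet. There the integrand is $O((1+|s|)^{-2})$ and converges to $\Phi'(s)f(0,s)$. Hence
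$$\int_\R f(0,s)\,(1+\sigma(s))^{-j}\,ds=0\qquad(j\geq12).$$

The function $(1+\sigma)^{-1}$ maps $\overline{\C_+}\cup\{\infty\}$ homeomorphically onto a closed Jordan domain. By Mergelyan's theorem, polynomials in this function uniformly approximate $(1+\sigma)^{12}(s+i)^{-3}(s-\zeta)^{-1}$ whenever $\im\zeta<0$. It follows that the Cauchy integral of $f(0,s)(s+i)^{-3}$ vanishes on the lower half-plane. The Poisson integral of this bounded continuous function is therefore holomorphic on $\C_+$. Thus $f(0,\cdot)$ has a holomorphic extension of polynomial growth.

Finally, by the Phragm\'en--Lindel\"of principle, $f(u,s)/(s+i)$ is bounded for every $u$ and is the Poisson integral of its boundary values. These are continuous in $(u,s)$, and by Lemma \ref{lemma graph} they tend to $0$ as $|s|\to\infty$, locally uniformly in $u$. The remaining assertions follow.
\end{proof}

We let $Y(F)\subset\Omega\cap\C^3$ be the graph $\{v=f_F(u,s),\ \im s>0\}$ of the extension. It is homeomorphic to $\R^4$.

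\begin{lemma}\label{lemma filling}
The following assertions hold.
\begin{enumerate}
\item $Y(F)$ is a smooth complex surface, and the vector $(0,1,\bar u)$ is not tangent to it at any point $(u,v,\tau)$.
\item\label{item orthogonal} No point of $Y(F)$ is orthogonal to a point of $F$.
\item\label{item closure} The closure of $Y(F)$ in $\Pb(V)$ is $Y(F)\cup F$.
\item\label{item canonical} If $F$ and $gF$ are translates, then $Y(gF)=gY(F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition \ref{prop Burgers} the equation $f_{\bar u}=(f^2/2)_s$ holds on $\C\times\R$ in the sense of distributions. Let $\psi\in C_c^\infty(\C)$. Then the function
$$s\mapsto\frac12\int_\C\psi\,f(\cdot,s)^2+\int_0^s\Big(\int_\C\psi_{\bar u}\,f(\cdot,t)\Big)dt$$
is continuous on $\overline{\C_+}$, holomorphic on $\C_+$ and constant on $\R$. So it is constant, and we have $f_{\bar u}=ff_s$ and $f_{\bar s}=0$ on $\C\times\C_+$. In particular $\bar\partial f$ is continuous, whence $f$ is locally H\"older continuous. By Cauchy's formula so is $f_s$, and elliptic regularity shows that $f$ is $C^1$. The independent vector fields $\partial_{\bar u}-f\partial_s$ and $\partial_{\bar s}$ annihilate the three functions $u$, $f$ and $s+\bar uf$. Hence the tangent spaces of $Y(F)$ are complex, and $Y(F)$ is a complex submanifold. Being a $C^1$-graph, it is transverse to the lines on which $u$ and $s$ are constant. This proves (1).

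Assertion (2) is clear for the point $\infty$. The construction commutes with the maps $n_{z'}$, so for the rest of (2) and for (3) we may assume that $o\in F$. For (2) we then have to show that $\tau\neq0$ on $Y(F)$. If $u=0$, then $\tau=s$. If $u\neq0$, then the holomorphic function $\tau(u,\cdot)$ has no zeros on $\R$, and $\tau/s\to1$ at infinity. This convergence is locally uniform in $u$, and comparison with $u=0$ shows that $\arg\tau$ changes from $\pi$ to $0$ along $\R$. By the argument principle there are no zeros in $\C_+$.

The closure of $Y(F)$ in $\C^3$ is $Y(F)\cup F^\circ$. For (3) we must thus show that $1/\tau$, $u/\tau$ and $v/\tau$ tend to $0$ along every sequence in $Y(F)$ which leaves all bounded sets. If $u$ is bounded, this follows from $f=o(|s|)$. If $|u|\to\infty$, it follows from Lemma \ref{lemma graph}(\ref{item growth}) and the maximum principle in $s$.

For (4) put $Y':=g^{-1}Y(gF)$. By (2) and (3) this surface lies in $\Omega\cap\C^3$ and has closure $Y'\cup F$. Fix $u_0\in\C$. The function $s$ is holomorphic on the plane $\{u=u_0\}$. Hence $(v-f_F(u_0,s))/(s+i)$ is holomorphic on the analytic set $Y'\cap\{u=u_0\}$, which has no isolated points. This function tends to $0$ at all accumulation points in $F$, including $\infty$. By the maximum principle it vanishes, and so $Y'\subset Y(F)$. The other inclusion follows by symmetry.
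\end{proof}

\begin{prop}\label{prop surface}
The group $\Gamma$ is the monodromy group of a spacelike surface which is not covered by the bidisc.
\end{prop}

\begin{proof}
By Lemma \ref{lemma filling}(\ref{item canonical}) the surface $Y:=g^{-1}Y(g\Lambda)$ does not depend on the choice of $g$ with $\infty\in g\Lambda$. It is therefore $\Gamma$-invariant. By Theorem \ref{thm Anosov}(\ref{item dynamics}) and Lemma \ref{lemma filling}(\ref{item orthogonal}), the images under $\Gamma$ of a compact subset of $Y$ accumulate only on $\Lambda$. So $\Gamma$ acts properly and freely on $Y$. Since $\partial\Gamma$ is a three-sphere, $\Gamma$ has cohomological dimension four, see \cite{BM}. Hence the aspherical four-manifold $S:=\Gamma\bs Y$ is compact. It is not covered by the bidisc, because $\Gamma$ is word hyperbolic.

A complex plane without non-zero null vectors in a Hermitian space of signature $(2,1)$ is positive definite. So it remains to exclude a null tangent direction at $y\in Y$. Such a direction is given by the projective line through $y$ and a point $z\in Q\cap y^\perp$. By Lemma \ref{lemma filling}(\ref{item orthogonal}) we have $z\notin\Lambda$, and Lemma \ref{lemma lines} provides a point $z'\in\Lambda$ which is orthogonal to $z$. By Witt's theorem we may assume that $z'=\infty$ and $z=[0:0:1:0]$. Then $y$ lies in the plane $u=0$, and the direction in question is $(0,1,0)$. This is ruled out by Lemma \ref{lemma filling}(1).
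\end{proof}

\section{Application of the maximum principle}

In this section $S$ is an arbitrary spacelike surface. On $\widetilde S$ we have holomorphic subbundles $L\subset L'$ of the trivial bundle $V$, where $L$ is the tautological line and $L'$ is the three-dimensional space which gives the projective tangent plane. Put $E:=L'/L$ and $N:=V/L'$. The Hermitian form is negative on $L$, positive on $E$ and negative on $N$, and we give each of these bundles the corresponding positive metric.

Differentiation along a holomorphic tangent vector $\xi$ defines maps $\theta_\xi:L\to E$ and $\theta_\xi:E\to N$. The first identifies the tangent bundle $T$ isometrically with $\Hom(L,E)$. The second fundamental form $\II(\xi,\eta):=\theta_\xi\theta_\eta$ is a holomorphic symmetric form on $T$ with values in $L^{-1}\otimes N$. These data form a polarized complex variation of Hodge structure with Hodge numbers $(1,2,1)$. By Griffiths' formula \cite{Gr} the curvature of $L\oplus E\oplus N$ is $\Theta(\xi,\bar\xi)=\theta_\xi^*\theta_\xi-\theta_\xi\theta_\xi^*$. Explicitly,
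\begin{gather}
\Theta_L(\xi,\bar\xi)=|\xi|^2,\qquad\Theta_N(\xi,\bar\xi)=-|\II(\xi,\cdot)|^2,\label{eq line bundles}\\
R(\xi,\bar\xi,\eta,\bar\eta)=|\II(\xi,\eta)|^2-|\la\xi,\eta\ra|^2-|\xi|^2|\eta|^2,\label{eq Gauss}
\end{gather}
where $R$ is the curvature tensor of the induced K\"ahler metric. At each point there are unitary frames in which $\II=\diag(\alpha_1,\alpha_2)$ with $\alpha_1\geq\alpha_2\geq0$. The $\alpha_i$ are continuous functions on $S$.

\begin{lemma}\label{lemma Schwarz}
One has $\alpha_1\leq1$. If $S$ is not covered by the bidisc, then $\alpha_2<1$.
\end{lemma}

\begin{proof}
We may assume that $\II\neq0$. Let $x$ be a point where $\alpha_1$ is maximal, and let $\xi$ be the first vector of a diagonalizing frame at $x$. Extend it to a local holomorphic vector field with $\nabla\xi=0$ at $x$. The function $\log|\II(\xi,\xi)|^2-2\log|\xi|^2$ has a local maximum at $x$. By \eqref{eq line bundles} and \eqref{eq Gauss} its complex Hessian in the direction $\xi$ is
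$$(1+\alpha_1^2)-2(2-\alpha_1^2)=3(\alpha_1^2-1).$$
Hence $\alpha_1\leq1$.

The bundle $L\otimes\det E\otimes N$ is flat, so the canonical bundle is $L^3\otimes N$. Thus $\det\II$ is a holomorphic section of $(L\otimes N)^4$, and its norm is $\alpha_1\alpha_2$. Let $\Delta$ denote the trace of the complex Hessian. Where $\alpha_2>0$, the smooth function $h:=\log(\alpha_1\alpha_2)\leq0$ satisfies
$$\Delta h=-2(2-\alpha_1^2-\alpha_2^2)\geq-4(1-e^h)\geq4h.$$
By the strong maximum principle the closed set $\{\alpha_2=1\}=\{h=0\}$ is open. If it is not empty, then $\II:T\to T^*\otimes L^{-1}\otimes N$ is a holomorphic isometry, and hence parallel. Its two isotropic lines then give a parallel orthogonal splitting of $T$ on $\widetilde S$. By de Rham's theorem and \eqref{eq Gauss}, the surface $\widetilde S$ is a product of two hyperbolic discs.
\end{proof}

For the remainder of the section we assume that $S$ is not covered by the bidisc.

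\begin{cor}\label{cor curvature}
The curvature of $S$ is strongly negative, the canonical bundle is ample, and $2c_2<c_1^2\leq3c_2$.
\end{cor}

\begin{proof}
Let $(x_{ij})$ be a complex $2\times2$-matrix. In a diagonalizing frame \eqref{eq Gauss} gives
\begin{align*}
-\sum R_{i\bar jk\bar l}\,x_{ij}\overline{x_{lk}}
={}&|x_{11}+x_{22}|^2+(1-\alpha_1^2)|x_{11}|^2+(1-\alpha_2^2)|x_{22}|^2\\
&+|x_{12}|^2+|x_{21}|^2-2\alpha_1\alpha_2\re(x_{12}\overline{x_{21}}).
\end{align*}
By Lemma \ref{lemma Schwarz} this form is positive definite. This is very strong negativity in the sense of \cite{Si}. It implies strong negativity and negative sectional curvature. In particular the Ricci curvature is negative, and the canonical bundle is ample.

For the last assertion we may pass to a finite cover on which $\rho$ lifts to $\SU(2,2)$. Put $\lambda=c_1(L)$ and $\kappa=-c_1(N)$ in real cohomology. The flatness of $V$ gives $c(E)(1+\lambda)(1-\kappa)=1$. With $T=E\otimes L^{-1}$ we find $c_1=\kappa-3\lambda$ and $c_2=3\lambda^2-2\lambda\kappa+\kappa^2$. Hence
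$$3c_2-c_1^2=2\kappa^2,\qquad c_1^2-2c_2=(\lambda-\kappa)(3\lambda+\kappa).$$
By \eqref{eq line bundles} and Lemma \ref{lemma Schwarz} the class $\lambda$ is K\"ahler, $\kappa$ is represented by a semipositive form, and $\lambda-\kappa$ by a non-zero semipositive form.
\end{proof}

The Riemannian symmetric space of $G$ parametrizes the negative definite planes of $V$, and also those of $\R^{4,2}$. To $y\in\widetilde S$ we attach the negative plane $L_y\oplus(L_y')^\perp\subset V$, and we let $\Pi(y)\subset\R^{4,2}$ be the corresponding plane. As in \cite{MST} we consider the associated family of fibers
$$\mathcal I:=\{(y,x)\in\widetilde S\times X\mid x\in\Pi(y)\},$$
which is a circle bundle over $\widetilde S$.

\begin{prop}\label{prop fibration}
The projection $\mathcal I\to X$ is a $\rho$-equivariant diffeomorphism.
\end{prop}

\begin{proof}
Let $\xi=(\xi_1,\xi_2)\neq0$ be a tangent vector at $y$, written in a diagonalizing frame. The derivative of $L\oplus(L')^\perp$ along $\xi+\bar\xi$ is the linear map $L\oplus N\to E$ with components $\theta_\xi$ and $\theta_\xi^*$. Its matrix has the columns $(\xi_1,\xi_2)$ and $(\alpha_1\bar\xi_1,\alpha_2\bar\xi_2)$. By Lemma \ref{lemma Schwarz} these have the same length only if $\alpha_1=1$ and $\xi_2=0$, and then they are not orthogonal. So the singular values $\mu_1\geq\mu_2$ of this matrix are distinct. By \eqref{eq singular} the derivative of $\Pi$ is a map $\Pi(y)\to\Pi(y)^\perp$ with singular values $\mu_1\pm\mu_2$, and is therefore injective. It follows that $\mathcal I\to X$ is a local diffeomorphism.

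We pull back the metric of $X$. Then $\pi_1(S)\bs\mathcal I$ is a closed Lorentzian manifold of constant curvature, and by Klingler's theorem \cite{Kl} every such manifold is geodesically complete. Hence $\mathcal I\to X$ is a covering. A fiber of $\mathcal I\to\widetilde S$ is mapped bijectively onto a timelike geodesic, which generates $\pi_1(X)$. So the covering has one sheet.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm classification} and \ref{thm fibration}]
The implication (1) $\Rightarrow$ (2) of Theorem \ref{thm classification} is Proposition \ref{prop surface}. Now let $S$ be as in (2). By Corollary \ref{cor curvature} it has the properties listed in Theorem \ref{thm fibration}(2). In particular $\widetilde S$ is contractible and $\pi_1(S)$ is torsion-free. The group $\pi_1(S)$ acts freely, properly and cocompactly on $\mathcal I$, and by Proposition \ref{prop fibration} it does so on $X$. Hence $\rho$ is injective and its image $\Gamma$ satisfies (1). Finally, $X\simeq\mathcal I\to\widetilde S$ is the required equivariant fibration by timelike geodesics.
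\end{proof}

\end{document}
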